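\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\bG}{\mathbf G}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\const}{\mathrm{const}}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1.}\ }

\begin{document}
\title{The Critical Capacity of the Hopfield Model is $0.138\ldots$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical capacity of the zero-temperature Hopfield model with independent $\pm1$ patterns. There is a number $\alpha_c$, given by a variational formula, such that with probability exponentially close to one every pattern is surrounded by an extensive energy barrier if $\alpha<\alpha_c$, and no pattern is if $\alpha\ge\alpha_c$. We prove that $0.138<\alpha_c<0.139$. This replaces the bound $\alpha_c\ge0.113$ of Feng, Shcherbina and Tirozzi, and shows that the capacity is strictly larger than its replica-symmetric value.
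\end{abstract}

\section{Introduction and Main Results}

The Hopfield model \cite{Hop} stores patterns $\xi^1,\dots,\xi^{p+1}\in\{-1,1\}^N$ in the energy function
\begin{equation}\label{H}
\cH(\sigma)=-\frac1{2N}\sum_{\mu=1}^{p+1}\sum_{j\ne k}\xi^\mu_j\xi^\mu_k\sigma_j\sigma_k,\qquad \sigma\in\{-1,1\}^N .
\end{equation}
The entries $\xi_j^\mu$ are independent uniform signs, and $p/N\to\alpha>0$. The zero-temperature dynamics flips one spin at a time and never increases $\cH$. A pattern is therefore memorized if it lies in a valley of the energy landscape with high walls. Let $\Omega_\delta^\mu$ be the set of configurations at Hamming distance $[\delta N]$ from $\xi^\mu$, and let $B^\mu_\delta$ be the set of those at a smaller distance.

\begin{definition}
For $1/N\le\delta\le1/2$, the height of the barrier of radius $\delta$ around $\xi^\mu$ is
\[
b_N^\mu(\delta)=\frac1N\Big(\min_{\Omega_\delta^\mu}\cH-\min_{B_\delta^\mu}\cH\Big).
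\]
\end{definition}

If $b_N^\mu(\delta)>0$, then $B_\delta^\mu$ contains a local minimum of $\cH$, and the dynamics cannot leave the ball from any point whose energy is below $\min_{\Omega_\delta^\mu}\cH$. The capacity problem asks for which $\alpha$ the height stays of order one for some $\delta$.

The replica-symmetric calculation of Amit, Gutfreund and Sompolinsky \cite{AGS} predicts the critical value $0.137906$. Replica symmetry breaking changes the prediction to about $0.13819$ \cite{SK}. Newman \cite{N} proved that barriers exist for $\alpha\le0.056$. Loukianova \cite{Lou} reached $0.071$, and Talagrand \cite{Tal} improved this further. These three works compare the sphere with the pattern itself. Feng, Shcherbina and Tirozzi \cite[Theorem 3]{FST} allowed any point of the ball, as we do, and obtained $\alpha\le0.113$. Stojnic \cite{Sto} used the first two levels of lifted random duality theory to compute the values $0.137906$ and $0.138186$ for this problem, and $0.1295$ and $0.1298$ for Newman's. A finite level of lifting bounds the minimal energy on a sphere from one side only, so it does not by itself locate the threshold. In the opposite direction, Loukianova \cite{Lou2} excluded local minima very close to a pattern. We know of no earlier proof that barriers of all radii disappear at some finite load.

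Limiting free energies have recently been found for the spherical perceptron \cite{OAI} and for the Hopfield model \cite{ABC}; see \cite{CM} for related work. We use one theorem from each of these two preprints. They are stated in Sec.~3 as Theorems A and B. These results describe equilibrium, whereas near the critical load the valleys around the patterns are only metastable. Our task is to find the minimal energy at a prescribed distance from a pattern, and to decide when it is monotone in that distance.

To state the results we need a Parisi functional. Let $\gamma:[0,1)\to[0,\infty)$ be nondecreasing, right-continuous and integrable. Let $\Phi_\gamma(r,x)$ solve
\begin{equation}\label{PDE}
\partial_r\Phi+\tfrac12\big(\Phi''+\gamma(r)(\Phi')^2\big)=0,\qquad \Phi(1,x)=|x|,
\end{equation}
where primes denote derivatives in $x$. For $L\ge0$ put $\Gamma(r)=\int_r^1\gamma$ and $\Lambda(r)=L+\Gamma(r)$. Throughout, $s=\sqrt\alpha$. Define
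\begin{equation}\label{u}
u(s,h)=\inf_{\gamma,L}\Big\{\Phi_\gamma(0,h)+\frac L2+\frac{s^2}2\int_0^1\frac{dr}{\Lambda(r)}\Big\}.
\end{equation}
Functionals of this form appear in the predictions of Montanari and Zhou \cite{MZ}. We say that an event holds \emph{with overwhelming probability} if its probability is at least $1-e^{-CN}$ for some $C>0$ and all large $N$.

\begin{theorem}\label{t1}
Let $\alpha\ge0.1373$, and for $0\le m\le1$ put
\[
g_\alpha(m)=\inf_{h\ge0}\{u(s,h)-hm\},\qquad E_\alpha(m)=\tfrac12\big(m^2+g_\alpha(m)^2-\alpha\big).
\]
For every $\e>0$, with overwhelming probability,
\[
\Big|\frac1N\min_{\Omega^\mu_\delta}\cH+E_\alpha(1-2\delta)\Big|\le\e\qquad\text{for all $\mu$ and all }0\le\delta\le\tfrac12 .
\]
\end{theorem}

We shall see that $u$ is continuously differentiable for $s,h>0$. Put
\begin{equation}\label{K}
K(s,h)=(1+h^2)u_h-hu=(1+h^2)^{3/2}\,\frac{\partial}{\partial h}\frac{u(s,h)}{\sqrt{1+h^2}} .
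\end{equation}

\begin{theorem}\label{t2}
There is a number $\alpha_c$ such that $K(\sqrt\alpha,h)\le0$ for all $h>0$ if and only if $\alpha\ge\alpha_c$. It satisfies
\[
0.138<\alpha_c<0.139 .
\]
\end{theorem}

Our main result is that this number is the critical capacity.

\begin{theorem}\label{t3}
{\rm(i)} If $\alpha<\alpha_c$, there are $\delta\in(0,\frac12)$ and $\e>0$ such that, with overwhelming probability, $b_N^\mu(\delta)\ge\e$ for all $\mu$.

{\rm(ii)} If $\alpha\ge\alpha_c$, then for every $\e>0$, with overwhelming probability, $b_N^\mu(\delta)\le\e$ for all $\mu$ and all $\delta\in[\frac1N,\frac12]$.
\end{theorem}

\begin{remark}
Taking $\gamma=0$ in \eqref{u} leads to the value $0.137906$ of \cite{AGS}. Thus the true capacity is strictly larger than the replica-symmetric one. The prediction of \cite{SK} lies inside our interval.
\end{remark}

\begin{remark}
Part (ii) is about barriers of height proportional to $N$. It does not exclude configurations near a pattern that are merely stable under single flips. The restriction $\delta\le\frac12$ is needed because larger balls contain all the states uncorrelated with the pattern.
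\end{remark}

\begin{remark}
Apart from one value of Euler's Gamma function, the numerical part of the proof uses only elementary functions and the Gaussian distribution function at explicitly listed points. No numerical solution of \eqref{PDE} or \eqref{u} is needed.
\end{remark}

Section 2 derives the three theorems from Lemmas 1--4 and Propositions 1--4, which are stated there as they are needed. Their proofs are in Sec.~3.

\section{Proof of Main Results}

Let $Z$ be a standard Gaussian variable and $W$ a Brownian motion. Let $\vp_t$ be the density of $W_t$, let $\vp=\vp_1$, and let $H(x)=\mathbb P(Z>x)$. We use the functions
\begin{gather*}
m_0(h)=1-2H(h),\qquad u_0(h)=\E|h+Z|=hm_0(h)+2\vp(h),\qquad S(h)=\frac{m_0(h)}h-2\vp(h),\\
c=c(h)=\frac4{\sqrt\pi}\vp(h),\qquad \tau(b)=1-\sqrt{1-b^2}\quad(0\le b\le1).
\end{gather*}
For an integrable random variable $X$, let $u(s,X)$ be defined by \eqref{u} with $\E\Phi_\gamma(0,X)$ in place of $\Phi_\gamma(0,h)$. We write $\cP(\gamma,L)$ for the expression being minimized. The first two lemmas are used in all the proofs.

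\begin{lemma}\label{l1}
If $X$ is not almost surely zero, the infimum $u(s,X)$ is attained. For any minimizer, $r_0=\inf\{r:\gamma(r)>0\}$ lies in $(0,1)$, and
\begin{equation}\label{opt}
q_0:=\E\,\Phi_\gamma'(r_0,X+W_{r_0})^2=\frac{s^2r_0}{\Lambda(0)^2}\le r_0,\qquad 0\le\Phi_\gamma''(0,\cdot)\le1 .
\end{equation}
The function $u(s,h)$ is convex on $(0,\infty)^2$ and has a locally Lipschitz gradient. If $(\gamma,L)$ is a minimizer at $(s,h)$, then $u_h=\Phi'_\gamma(0,h)$. Wherever the second derivatives exist,
\begin{equation}\label{hess}
u_{hh}\le\Phi_\gamma''(0,h),\qquad 0\le\nabla^2u\le\mathrm{diag}\big(1/s,\ \Phi''_\gamma(0,h)\big).
\end{equation}
\end{lemma}

We measure the departure from replica symmetry by
\[
D=s+u_0(h)-u(s,h),\qquad d=u_h(s,h)-m_0(h).
\]
Substitution in \eqref{K} gives
\begin{equation}\label{Kdec}
\frac{K(s,h)}h=S(h)-s+D+\Big(h+\frac1h\Big)d .
\end{equation}

\begin{lemma}\label{l2}
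Let $s,h>0$, and let $\gamma,r_0,q_0$ belong to a minimizer at $(s,h)$. Write $\vp=\vp(h)$.

{\rm(a)} We have $d\ge0$, $\ 0\le D\le0.0882\,\vp\le0.0352$, $\ q_0\ge\max\{m_0(h)^2,2r_0/\pi\}$, and
\[
u_h^2\le\frac{h^2}{1+0.744h^2}.
\]

{\rm(b)} Define $\hat h\ge h$ by $m_0(\hat h)=u_h$. Then $\Phi_\gamma''(0,h)\le2\vp(\hat h)/\sqrt{r_0}$.

{\rm(c)} If $h\ge1$, then $r_0\ge1-c^2$, $\ D\le\vp\,\tau(c)/6$, and
\[
2D-\frac{\vp\,\tau(c/2)}6-\frac{\vp\,c^4}{2(1-c^2)}\ \le\ \frac dh\ \le\ \frac{\vp\,\tau(3c/2)}{2(1-c^2)} .
\]
\end{lemma}

\pf{Theorem \ref{t1}}
By a union bound it suffices to consider $\mu=1$. After the change of variables $\sigma_i\to\xi^1_i\sigma_i$ we may assume that $\xi^1=(1,\dots,1)$. The other patterns then form a $p\times N$ matrix $\Xi$ of independent signs, and
\begin{equation}\label{mg}
-\frac{\cH(\sigma)}N=\frac12\Big(m(\sigma)^2+g(\sigma)^2-\frac{p+1}N\Big),\qquad m(\sigma)=\frac1N\sum_i\sigma_i,\quad g(\sigma)=\frac{|\Xi\sigma|}N .
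\end{equation}
For $h>0$ put
\[
M_N(h)=\max_\sigma\{g(\sigma)+hm(\sigma)\}=\frac1N\max_{\sigma,\,|y|\le1}\Big\{(y,\Xi\sigma)+h\sum_i\sigma_i\Big\}.
\]
This is a convex $N^{-1/2}$-Lipschitz function of $\Xi$. By Talagrand's convex concentration inequality \cite{Tal95}, for each $\e>0$ it is within $\e$ of its mean with overwhelming probability. The main step is to show that
\begin{equation}\label{conv}
\E M_N(h)\to u(s,h)\qquad\text{for } s\ge0.3705,\ h>0 .
\end{equation}
Note that $0.3705^2<0.1373$.

We cannot simply make $\Xi$ Gaussian, since $y$ may put a finite part of its mass on a few patterns. Following \cite{ABC}, we keep these patterns as a random field. For $a\in\R^n$ with $|a|\le1$ put
\[
\vt=\sqrt{1-|a|^2},\qquad Y=\sum_{j=1}^na_j\eta_j,
\]
where the $\eta_j$ are independent signs. Let $Y_i$ be independent copies of $Y$, let $\bG$ be an independent $p\times N$ standard Gaussian matrix, and set
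\[
M_N^G(h,a)=\frac1N\E\max_\sigma\Big\{\vt|\bG\sigma|+\sum_i(h+Y_i)\sigma_i\Big\}.
\]

\begin{lemma}\label{l3}
For all $s,h>0$,
\[
\liminf_N\E M_N(h)\ge\liminf_NM^G_N(h,0),\qquad \limsup_N\E M_N(h)\le\sup_{n,a}\limsup_NM_N^G(h,a).
\]
\end{lemma}

\begin{lemma}\label{l4}
For all $s,h,R>0$ and $|a|\le1$,
\begin{align}
\liminf_NM^G_N(h,0)&\ge u(s,h),\label{G1}\\
\limsup_NM^G_N(h,a)&\le s\vt+\E|h+Y+\vt Z|,\label{G2}\\
R\limsup_NM^G_N(h,a)&\le\frac{\vt^2R^2}2+\sup_{\rho>0}\Big\{\rho\,u\Big(s,\frac{R(h+Y)}\rho\Big)-\frac{\rho^2}2\Big\}.\label{G3}
\end{align}
\end{lemma}

The next statement shows that, at the loads of interest, nothing is gained by using the other patterns in this way.

\begin{proposition}\label{p1}
Let $h>0$. Then
\begin{align}
\E|h+Y+\vt Z|&\le u_0(h)+\min\Big\{0.08\,\frac{1-\vt^2}\vt,\ 0.2022\Big\},\label{Y1}\\
\E|h+Y+\vt Z|&\le h+\min\Big\{\frac1{4h},\ \frac{81}{256h^3}\Big\}.\label{Y2}
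\end{align}
If $s\ge0.3705$ and $\vt>0$, then
\begin{equation}\label{Y3}
\vt\,u\big(s,(h+Y)/\vt\big)\le u(s,h).
\end{equation}
\end{proposition}

\begin{proposition}\label{p2}
Let $s\ge0.3705$. Then $R(h)=u(s,h)-hu_h(s,h)$ is positive, and $hR(h)$ is strictly increasing on $(0,\infty)$.
\end{proposition}

The lower bound in \eqref{conv} follows from Lemma \ref{l3} and \eqref{G1}. For the upper bound use \eqref{G3} with $R=R(h)$. Given $\rho$, put $\rho_1^2=\rho^2+R^2|a|^2$. Inequality \eqref{Y3}, applied to the field $Rh/\rho_1$ and the vector $Ra/\rho_1$, gives $\rho\,u(s,R(h+Y)/\rho)\le\rho_1u(s,Rh/\rho_1)$. Hence
\[
R\limsup_NM_N^G(h,a)\le\frac{R^2}2+\sup_{\rho_1>0}\Big\{\rho_1u\Big(s,\frac{Rh}{\rho_1}\Big)-\frac{\rho_1^2}2\Big\}.
\]
With $h_1=Rh/\rho_1$, the derivative of the last expression in $\rho_1$ is $R(h_1)-\rho_1$. It has the sign of $h_1R(h_1)-hR(h)$. By Proposition \ref{p2} the supremum is attained at $\rho_1=R$, so the right side equals $Ru(s,h)$. Lemma \ref{l3} now gives \eqref{conv}.

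Let $g_N(m)$ be the maximum of $g(\sigma)$ over $m(\sigma)=m$. If $\sigma^h$ attains $M_N(h)$, then $m(\sigma^h)$ is a subgradient of the convex function $M_N$ at $h$, and
\[
g_N(m(\sigma^h))=M_N(h)-hm(\sigma^h).
\]
Apply \eqref{conv} and concentration at $h$ and at two nearby points. Since $u$ is differentiable, with overwhelming probability $m(\sigma^h)$ is as close as we wish to $u_h$, and $g_N(m(\sigma^h))$ to $R(h)=g_\alpha(u_h)$. By Lemma \ref{l2}(a), $u_h$ takes every value in $(0,1)$. Flipping $N|m-m'|/2$ spins shows that
\[
|g_N(m)-g_N(m')|\le\|\Xi\|\sqrt{2|m-m'|/N},
\]
and $\|\Xi\|\le\const\sqrt N$ with overwhelming probability. The function $g_\alpha$ is concave and upper semicontinuous on $[0,1]$, hence continuous. Finitely many values of $h$ therefore suffice to approximate $g_N$ by $g_\alpha$ uniformly on $[0,1]$. The theorem follows from \eqref{mg}. \qed

\pf{Theorem \ref{t2}}
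Put $s_-=\sqrt{0.138}=0.371483\ldots$ and $s_+=\sqrt{0.139}=0.372827\ldots$ The following two propositions come from \eqref{Kdec} and Lemma \ref{l2}.

\begin{proposition}\label{p3}
The function $S$ is concave on $[1,3]$. If $s\ge s_-$, then $K(s,h)<0$ for $0<h\le1.6$ and for $h\ge3$. If $s\ge s_+$, then $K(s,h)<0$ for all $h>0$.
\end{proposition}

\begin{proposition}\label{p4}
If $0<s\le s_-$, then $K(s,2.14)>0$.
\end{proposition}

It remains to show that $K$ is strictly decreasing in $s$ on the rectangle $[s_-,s_+]\times[1.6,3]$. Indeed, $\max_{1.6\le h\le3}K(s,h)$ then has exactly one zero $s_c$ in $[s_-,s_+]$, this zero is interior, and $\alpha_c=s_c^2$ has the required properties.

On the rectangle, Lemma \ref{l2}(c) gives $D\le0.0006$ and $r_0^{-1/2}\le1.033$. Since $u$ is convex in $s$, and $u(s',h)\le s'+u_0(h)$ for every $s'>0$, letting $s'\to0$ gives
\[
u_s\ge1-D/s>0.99 .
\]
A symmetric matrix between $0$ and $\mathrm{diag}(A_1,A_2)$ has off-diagonal entry at most $\frac12\sqrt{A_1A_2}$ in absolute value. So \eqref{hess} and Lemma \ref{l2}(b) give, almost everywhere,
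\[
|u_{sh}|\le\frac12\Big(\frac{1.033\cdot2\vp(h)}{s_-}\Big)^{1/2}\le0.834\sqrt{2\vp(h)} .
\]
The function $(h+1/h)\sqrt{2\vp(h)}$ decreases for $h\ge1.6$ and is less than $1.05$ at $1.6$. Therefore
\[
\frac{K_s}h=\Big(h+\frac1h\Big)u_{sh}-u_s\le0.88-0.99<0
\]
almost everywhere on the rectangle. Since $K$ is Lipschitz there, it is strictly decreasing in $s$ for every $h$. \qed

\pf{Theorem \ref{t3}}
(ii) We have $E_\alpha(u_h)=\frac12(u_h^2+R(h)^2-\alpha)$. This is locally Lipschitz in $h$, and its derivative is $(u_h-hR(h))u_{hh}=Ku_{hh}\le0$. As $u_h$ increases from $0$ to $1$, the function $E_\alpha$ is nonincreasing on $[0,1]$. The assertion follows from Theorem \ref{t1}.

(i) Again it suffices to take $\mu=1$. We claim that (i) holds as soon as there are $0<h_1<h_2$ and $U_1,U_2$ with
\begin{equation}\label{crit}
\limsup_N\E M_N(h_1)\le U_1,\qquad \liminf_N\E M_N(h_2)\ge U_2,\qquad \frac{U_1}{\sqrt{1+h_1^2}}<\frac{U_2}{\sqrt{1+h_2^2}} .
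\end{equation}
After changing $U_1$ and $U_2$ slightly, we may assume that $M_N(h_1)\le U_1$ and $M_N(h_2)\ge U_2$ with overwhelming probability. Put $g_1=U_1/(1+h_1^2)$ and $m_1=h_1g_1>0$. Let $\sigma^0$ attain $M_N(h_2)$. By the Cauchy--Schwarz inequality,
\[
U_1+(h_2-h_1)m_1=g_1+h_2m_1\le\frac{\sqrt{1+h_2^2}}{\sqrt{1+h_1^2}}\,U_1<U_2\le U_1+(h_2-h_1)m(\sigma^0).
\]
So $m(\sigma^0)$ exceeds $m_1$ by a positive constant. Thus $\delta=(1-m_1)/2$ lies in $(0,\frac12)$, and $\sigma^0\in B^1_\delta$ for large $N$. On $\Omega^1_\delta$ we have $g(\sigma)\le U_1-h_1m(\sigma)=g_1+O(1/N)$. Consequently
\[
\max_{\Omega^1_\delta}(m^2+g^2)\le\frac{U_1^2}{1+h_1^2}+O(1/N),\qquad m(\sigma^0)^2+g(\sigma^0)^2\ge\frac{U_2^2}{1+h_2^2},
\]
and \eqref{mg} proves the claim. We verify \eqref{crit} in three ranges of $s$.

(1) $0.3705\le s<\sqrt{\alpha_c}$. By Theorem \ref{t2}, $u(s,h)/\sqrt{1+h^2}$ is strictly increasing on some interval. Now use \eqref{conv}.

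(2) $0.26\le s<0.3705$. Take $h_1=2.1$ and $h_2=2.2$. The difference $\E|h_1+Y+\vt Z|-u_0(h_1)$ is at most $0.24(1-\vt)$ for $\vt\ge\frac12$, by \eqref{Y1}. It is at most $1/(4h_1)<0.13$ for $\vt\le\frac12$, by \eqref{Y2}. In both cases it is at most $s(1-\vt)$. By Lemma \ref{l3} and \eqref{G2} we may take $U_1=s+u_0(2.1)$. By Lemma \ref{l3}, \eqref{G1} and Lemma \ref{l2}(c) we may take $U_2=s+u_0(2.2)-1.9\cdot10^{-5}$.

The function $w(h)=(s+u_0(h))/\sqrt{1+h^2}$ has derivative $h(1+h^2)^{-3/2}(S(h)-s)$. Since $S$ is concave, $S(2.1)>0.371209$ and $S(2.2)>0.370956$, we get
\[
\sqrt{1+h_2^2}\,\big(w(h_2)-w(h_1)\big)\ge\frac{2.2}{5.84}\int_{2.1}^{2.2}(S(h)-0.3705)\,dh>2.1\cdot10^{-5}.
\]
This gives \eqref{crit}.

(3) $s<0.26$. Take $h_1=1.5$ and $h_2=1/s$. By Lemma \ref{l3}, \eqref{G2} and \eqref{Y2} we may take $U_1=s+1.59375$. The choice $\sigma=\xi^1$ gives $U_2=s+1/s$. The last condition in \eqref{crit} reads $(s+1.59375)^2<3.25(1+s^2)$, which is true for $0<s\le0.26$. \qed

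\section{Auxiliary Results}

We use the following standard facts about \eqref{PDE}; see \cite{AC,CHL} and \cite[Sec.~6]{AMS}. The function $\Phi_\gamma(r,\cdot)$ is even, convex and $1$-Lipschitz, and it is smooth for $r<1$. It has the representation
\begin{equation}\label{control}
\Phi_\gamma(r,x)=\sup_{|v|\le1}\E\Big[\Big|x+W_1-W_r+\int_r^1\gamma v\Big|-\frac12\int_r^1\gamma v^2\Big],
\end{equation}
where $v$ is progressively measurable. The derivative of $\E\Phi_\gamma(0,X)$ in an admissible direction $\tilde\gamma-\gamma$ is
\begin{equation}\label{der}
\frac12\int_0^1(\tilde\gamma-\gamma)q,\qquad q(r)=\E\,\Phi'_\gamma(r,X_r)^2,\qquad dX_r=\gamma(r)\Phi_\gamma'(r,X_r)dr+dW_r,\quad X_0=X .
\end{equation}
The function $q$ is continuous on $[0,1)$. In particular, $\Phi_\gamma$ is increasing in $\gamma$ and $\frac12$-Lipschitz in $\gamma$ for the $L^1$ norm. Together with the controls $v=\pm1$ this gives
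\begin{equation}\label{sandwich}
|x|\le\Phi_\gamma(r,x)-\tfrac12\Gamma(r)\le\Phi_0(r,x)=\E|x+W_{1-r}| .
\end{equation}

We also need that, for $r<1$,
\begin{equation}\label{shape}
\Phi_\gamma'(r,x)\ge\Phi_0'(r,x)\quad\text{and}\quad\Phi_\gamma'''(r,x)\le0\qquad\text{for }x\ge0 .
\end{equation}
To check this, take $\gamma$ to be a bounded step function and replace $|x|$ by $\beta^{-1}\log\cosh\beta x$. The functions $w_1=\Phi_\gamma'-\Phi_0'$ and $w_2=\Phi_\gamma'''$ are bounded and odd. On $x>0$ they satisfy
\[
\partial_rw_1+\tfrac12w_1''=-\gamma\Phi_\gamma'\Phi_\gamma''\le0,\qquad \partial_rw_2+\tfrac12w_2''+\gamma\Phi_\gamma'w_2'+3\gamma\Phi_\gamma''w_2=0,
\]
with $w_1=0$ and $w_2\le0$ at $r=1$. The maximum principle on the half-line gives $w_1\ge0\ge w_2$. The inequality between the first derivatives and the concavity of $\Phi_\gamma'$ both pass to the limit.

\pf{Lemma \ref{l1}}
By \eqref{sandwich}, $\cP\ge\Lambda(0)/2$, so $\Lambda_n(0)$ is bounded along a minimizing sequence. Passing to a subsequence, we may assume that $\Lambda_n(0)\to\ell$ and that $\gamma_n\to\gamma$ in $L^1[0,r]$ for every $r<1$. Put $L=\ell-\Gamma(0)\ge0$. Then $\Lambda_n\to\Lambda$ on $[0,1)$. By \eqref{sandwich}, $\Phi_{\gamma_n}(r,x)-\Gamma_n(r)/2$ is within $\sqrt{1-r}$ of $|x|$. Comparing the solutions on $[0,r]$ and letting $r\to1$, we see that $\Phi_{\gamma_n}(0,\cdot)-\Gamma_n(0)/2$ converges uniformly to $\Phi_\gamma(0,\cdot)-\Gamma(0)/2$. By Fatou's lemma, $(\gamma,L)$ is a minimizer.

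Put $\bar q(r)=s^2\int_0^r\Lambda^{-2}$. Increasing $L$ shows that $\bar q(1)\le1$. Hence $s\le\Lambda(0)$ and $\int_0^1\Lambda^{-1}\le1/s$. By \eqref{der}, the derivative of $\cP$ in the direction $\tilde\gamma-\gamma$ is $\frac12\int(\tilde\gamma-\gamma)(q-\bar q)$. The directions $1_{[r,1)}$ and $\pm\gamma$ show that
\[
F(r)=\int_r^1(q-\bar q)
\]
is nonnegative and vanishes on the support of the measure with distribution function $\gamma$.

If $\gamma=0$, then $L=s$ and $\bar q(r)=r$, while $1-q(r)\ge\const\sqrt{1-r}$ near $r=1$. This contradicts $F\ge0$, so $r_0<1$. If $r_0=0$, then $F(0)=0$ forces $q(0)\le\bar q(0)=0$, which contradicts \eqref{shape}. So $r_0$ is an interior minimum of $F$, and $q(r_0)=\bar q(r_0)$. This is the first part of \eqref{opt}.

Let $v=\Phi'_\gamma(r_0,\cdot)$. Since $v^2$ is even and increasing in $|x|$, we have $\E v(W_{r_0})^2\le q_0$. By \eqref{shape} and Gaussian integration by parts,
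\[
\Phi_\gamma''(0,x)\le\Phi_\gamma''(0,0)=r_0^{-1}\E[v(W_{r_0})W_{r_0}]\le\sqrt{q_0/r_0}\le1 .
\]

By \eqref{control}, $\Phi_\gamma(0,h)$ is jointly convex in $(\gamma,h)$. Also $s^2/\Lambda$ is jointly convex in $(s,\Lambda)$. Hence $u$ is convex. If we freeze a minimizer at $(s,h)$, then $\cP$ becomes a smooth function of $(s',h')$ that lies above $u$ and touches it at $(s,h)$. Its Hessian is $\mathrm{diag}(\int\Lambda^{-1},\Phi_\gamma''(0,h'))\le\mathrm{diag}(1/s,1)$. This gives the remaining assertions. \qed

\pf{Lemma \ref{l2}}
For any pair $(\gamma,L)$ define
\begin{gather*}
\Delta(x)=u_0(x)+\tfrac12\Gamma(0)-\Phi_\gamma(0,x),\\
C=\frac{\Lambda(0)}2+\frac{s^2}2\int_0^1\frac{dr}\Lambda-s=\frac12\int_0^1(1-r)\gamma\,dr+\frac12\int_0^1\frac{(\Lambda-s)^2}\Lambda\,dr .
\end{gather*}
Then
\begin{equation}\label{DC}
D=\max_{\gamma,L}\{\Delta(h)-C\}.
\end{equation}
The pair $(0,s)$ gives $D\ge0$. From now on $(\gamma,L)$ is a minimizer and $\Delta=\Delta(h)$. Thus $D=\Delta-C$ and $d=-\Delta'(h)$, and $d\ge0$ by \eqref{shape}.

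Let $Q(t)=\E\Phi_0'(t,h+W_t)^2$. This is the mean of $\mathrm{sign}(h+Z_1)\,\mathrm{sign}(h+Z_2)$ for standard Gaussians with correlation $t$. So $Q(1)=1$ and
\[
Q'(t)=\frac2\pi\,\frac{e^{-h^2/(1+t)}}{\sqrt{1-t^2}} .
\]
For $h\ge1$ the function $e^{-h^2/(1+t)}/\sqrt{1+t}$ increases on $[0,1]$. Hence
\begin{equation}\label{Q}
1-Q(t)\le\frac2\pi\arccos t\quad(h>0),\qquad 1-Q(t)\le c\sqrt{1-t}\quad(h\ge1).
\end{equation}
By \eqref{shape} and \eqref{opt}, $Q(r_0)\le q_0\le r_0$. This gives $q_0\ge2r_0/\pi$, and $r_0\ge1-c^2$ for $h\ge1$. Jensen's inequality gives $q_0\ge u_h^2\ge m_0(h)^2$.

Next we test \eqref{control} with a martingale, as in the dual form of the Parisi formula \cite{AMS,Mou}. Let $k$ be a deterministic function with $\int_0^1k^2=1$, and let $v_r$ be the martingale with terminal value $v_1=\mathrm{sign}(h+\int_0^1k\,dW)$. Since $|x|\ge v_1x$,
\[
\Phi_\gamma(0,h)\ge hm_0(h)+2\vp\int_0^1k+\frac12\int_0^1\gamma(r)\,Q\Big(\int_0^rk^2\Big)dr .
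\]
Consequently, if $\lambda>0$ and $1-Q(\int_0^rk^2)\le(1-r)/\lambda$ for all $r$, then
\begin{equation}\label{dual}
\Delta\le2\vp\Big(1-\int_0^1k\Big)+\frac C\lambda .
\end{equation}
By \eqref{Q} we may take $\lambda=1$ and $k^2=\frac\pi2\cos\frac{\pi r}2$. Then $\int_0^1k=\sqrt{2/\pi}\int_0^{\pi/2}\sqrt{\cos x}\,dx=0.95597\ldots$, so $D\le0.0882\vp$.

For $h\ge1$ and $b=\lambda c\le1$, take instead $k^2=2b^{-2}\min(1-r,\tau)$ with $\tau=\tau(b)$. Then $\int_0^1k^2=1$ and $\int_r^1k^2\le(1-r)^2/b^2$, so this $k$ is admissible by \eqref{Q}. Moreover,
\[
\int_0^1k=\frac{1-\tau/3}{\sqrt{1-\tau/2}}\ge1-\frac\tau{12},
\]
as one sees by squaring. Thus $\Delta\le\vp\tau(\lambda c)/6+C/\lambda$. We use this with $\lambda=1,\frac32,\frac12$; note that $c\le0.55$. Since $C=\Delta-D\le\Delta$, we get
\begin{equation}\label{Delta}
D\le\frac{\vp\tau(c)}6,\qquad 2D-\frac{\vp\tau(c/2)}6\le\Delta\le\frac{\vp\tau(3c/2)}2 .
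\end{equation}

We now relate $d$ to $\Delta$. Since $\gamma=0$ on $[0,r_0)$, we have $\Delta(\cdot)=f*\vp_{r_0}$, where by \eqref{sandwich}
\begin{equation}\label{f}
0\le f(x):=\Phi_0(r_0,x)+\tfrac12\Gamma(0)-\Phi_\gamma(r_0,x)\le\bar f(x):=\Phi_0(r_0,x)-|x| .
\end{equation}
Differentiation gives
\[
r_0d=h\Delta-J(f),\qquad J(f)=\int xf(x)\vp_{r_0}(h-x)\,dx .
\]
The functional $J$ is nonnegative on even nonnegative functions, so $0\le J(f)\le J(\bar f)$. Also $(\bar f*\vp_{r_0})(h)=\int_{r_0}^1\vp_t(h)\,dt$. For $h\ge1$ we have $\vp_t(h)\le\vp(h)$ when $t\le1$, and so
\[
J(\bar f)=h\int_{r_0}^1\Big(1-\frac{r_0}t\Big)\vp_t(h)\,dt\le\frac{h\vp\,(1-r_0)^2}{2r_0}.
\]
Together with \eqref{Delta}, $d\ge0$ and $1-c^2\le r_0\le1$, this proves (c).

Let $v=\Phi_\gamma'(r_0,\cdot)$ and $V=h+\sqrt{r_0}Z$, so that $u_h=\E v(V)$. Since $|v|\le1$,
\[
\sqrt{r_0}\,\Phi_\gamma''(0,h)=\E[v(V)(Z+\hat h)]-\hat h\,m_0(\hat h)\le u_0(\hat h)-\hat h\,m_0(\hat h)=2\vp(\hat h).
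\]
This is (b).

It remains to bound $u_h$. The density of $V$ is an even function times $e^{hx/r_0}$, and $v$ is odd. Hence $u_h=\E[v(V)\tanh(hV/r_0)]$. With $z=h^2/r_0$, the same symmetry and $\cosh x\le e^{x^2/2}$ give
\[
1-\E\tanh^2(hV/r_0)=e^{-z/2}\,\E\frac1{\cosh(\sqrt zZ)}\ge\frac{e^{-z/2}}{\sqrt{1+z}}\ge\frac{1-0.256z}{1+0.744z}.
\]
For the last step, compare logarithmic derivatives while the right side is positive. The comparison reduces to $0.024-0.107072z+0.190464z^2\ge0$, and this quadratic has no real root. The Cauchy--Schwarz inequality and $q_0\le r_0\le1$ now give
\[
u_h^2\le\frac{r_0z}{1+0.744z}\le\frac{h^2}{1+0.744h^2}. \qquad\qed
\]

\pf{Lemma \ref{l3}}
This is a zero-temperature version of the reduction in \cite{ABC}, based on the interpolation of Carmona and Hu \cite{CH}. For $\kappa>0$ and $\vt\le1$ let $\mathcal Y=\{y:|y|\le\vt,\ \max_\mu|y_\mu|\le\kappa\}$. For fixed fields $x_i$ and a matrix $A$ with at most $p$ rows put
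\[
T(A)=\frac1N\max_{\sigma,\,y\in\mathcal Y}\Big\{(y,A\sigma)+\sum_ix_i\sigma_i\Big\}.
\]
We claim that $|\E T(\Xi)-\E T(\bG)|\le\omega(\kappa)$, where $\omega(\kappa)\to0$ as $\kappa\to0$, uniformly in $N$, $\vt$ and the fields.

Replace $\mathcal Y$ by an $\e$-net in $\mathcal Y$ with at most $(3/\e)^p$ points. Then replace the maximum by $\beta^{-1}\log\sum\exp(\beta\,\cdot)$. The errors are at most $\const\,\e$ and $\const\,\beta^{-1}\log(3/\e)$. Interpolate along $A=\sqrt t\,\Xi+\sqrt{1-t}\,\bG$. As a function of the entry $A_{\mu i}$, the Gibbs average $F=\langle y_\mu\sigma_i\rangle$ satisfies $|F''|\le8\beta^2\langle|y_\mu|^3\rangle$. Changing this entry by at most $2$ changes the last average by a factor at most $e^{4\beta\kappa}$. Integration by parts is exact for the Gaussian entries, and for a sign $\eta$,
\[
\big|\E\,\eta F(x+\sqrt t\eta)-\sqrt t\,\E F'(x+\sqrt t\eta)\big|\le t\sup_{|z|\le1}|F''(x+z)| .
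\]
So the derivative in $t$ is bounded by
\[
\const\,\beta^2e^{4\beta\kappa}N^{-1}\sum_{\mu,i}\E\langle|y_\mu|^3\rangle\le\const\,\beta^2e^{4\beta\kappa}\kappa .
\]
Choosing first $\e$, then $\beta$, then $\kappa$ proves the claim.

In the Gaussian problem with $a=0$ the optimal $y$ is uniformly distributed on the unit sphere. It therefore belongs to $\mathcal Y$, with $\vt=1$, with probability tending to one. The claim gives the first inequality of the lemma.

For the second, let $n=\lceil\kappa^{-2}\rceil$. Any $y$ in the unit ball satisfies $|y_\mu|\le\kappa$ outside some set $I$ of $n$ indices. Round its coordinates in $I$ towards zero, to a point $a$ of a fixed finite grid within distance $\kappa$. This costs at most $\kappa\|\Xi\|/\sqrt N$. Thus $M_N(h)$ is, up to this error, at most the maximum over $(I,a)$ of $T$, formed with the rows outside $I$, the radius $\vt=\sqrt{1-|a|^2}$ and the fields $x_i=h+\sum_{\mu\in I}a_\mu\Xi_{\mu i}$. There are polynomially many pairs $(I,a)$, and each of these quantities is a convex $N^{-1/2}$-Lipschitz function of $\Xi$. By concentration, the mean of the maximum exceeds the maximum of the means by $o(1)$. Condition on the rows in $I$ and apply the claim. Then drop the constraint $|y_\mu|\le\kappa$ and add $n$ Gaussian rows, which can only increase the maximum. We obtain
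\[
\E M_N(h)\le\max_aM_N^G(h,a)+\omega(\kappa)+\const\,\kappa+o(1).
\]
Let $N\to\infty$ and then $\kappa\to0$. \qed

\pf{Lemma \ref{l4}}
Inequality \eqref{G2} is the Sudakov--Fernique comparison of the process $(y,\bG\sigma)$, $|y|=1$, with $\sqrt N(y,z)+(z',\sigma)$, where $z,z'$ are independent standard Gaussian vectors.

For the other two inequalities we state the cited results in our normalization. For a nondecreasing $\zeta:[0,1]\to[0,1]$ put
\[
\cE(\zeta)=\frac12\int_0^1\Big(\frac1{\int_r^1\zeta}-\frac1{1-r}\Big)dr .
\]
The integrand is nonnegative.

\begin{thmA}[{\cite[main theorem]{OAI}}]
Let $f$ be bounded and continuous, and let $dy$ be the uniform probability measure on the unit sphere of $\R^p$. Then
\[
\lim_N\frac1N\E\log\int e^{\sum_if((\bG^Ty)_i)}dy=\inf_\zeta\Big\{\sup_v\E\Big[f\Big(W_1+\int_0^1\zeta v\Big)-\frac12\int_0^1\zeta v^2\Big]+\alpha\cE(\zeta)\Big\},
\]
where $v$ ranges over progressively measurable controls of finite cost.
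\end{thmA}

\begin{thmB}[{\cite[Theorem 1.3]{ABC}}]
Let $X$ be a finite linear combination of independent signs, and let $X_i$ be independent copies of $X$, independent of $\bG$. For $\beta>0$,
\begin{multline*}
\lim_N\frac1N\E\log2^{-N}\sum_\sigma\exp\Big(\frac\beta{2N}|\bG\sigma|^2+\beta\sum_iX_i\sigma_i\Big)\\
=\sup_{t>0}\Big\{\alpha\Big(\log t-\frac{t^2-1}2\Big)+\inf_\zeta\big[\E\psi(0,\beta X)+\alpha\cE(\zeta)\big]\Big\}.
\end{multline*}
Here $\zeta$ ranges over distribution functions of probability measures with compact support in $[0,1)$, and $\psi$ solves $-\partial_r\psi=\frac12\alpha\beta t^2(\psi''+\zeta(\psi')^2)$ with $\psi(1,x)=\log\cosh x$.
\end{thmB}

To prove \eqref{G1}, note that $M^G_N(h,0)=N^{-1}\E\max_{|y|=1}\sum_i|h+(\bG^Ty)_i|$. Apply Theorem A to $f(x)=\beta\min(|h+x|,\ell)$, and put $\gamma=\beta\zeta$. After rescaling the control, we find that $\liminf M_N^G(h,0)$ is at least the infimum over $\gamma\le\beta$ of
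\[
\sup_{|v|\le1}\E\Big[\min\Big(\Big|h+W_1+\int_0^1\gamma v\Big|,\ell\Big)-\frac12\int_0^1\gamma v^2\Big]+\frac\alpha2\int_0^1\Big(\frac1{\Gamma(r)}-\frac1{\beta(1-r)}\Big)dr .
\]
Put $A=2s+4$ and $\e_\ell=\E(h+A+|Z|-\ell)_+$. If $\Gamma(0)>A$, take $v=1$ until $\int_0^r\gamma$ reaches $A$, and $v=0$ afterwards. The first term is then at least $h+A/2-\e_\ell\ge u(s,h)-\e_\ell$. If $\Gamma(0)\le A$, the first term is at least $\Phi_\gamma(0,h)-\e_\ell$. In this case take $L=\beta^{-1/4}$ and restrict the last integral to $r\le1-\beta^{-1/2}$. This shows that it is at least $\int_0^1\Lambda^{-1}-\beta^{-1/4}-\beta^{-1/2}$. In both cases the whole expression is at least $u(s,h)-\e_\ell-O(\beta^{-1/4})$. Let $\beta,\ell\to\infty$.

To prove \eqref{G3}, use $R\vt g\le(R^2\vt^2+g^2)/2$ with $g=|\bG\sigma|/N$. Multiply $\sigma_i$ and the $i$th column of $\bG$ by a new independent sign. The field $R(h+Y)$ then becomes a linear combination $X$ of $n+1$ independent signs, and $|X|$ has the law of $R|h+Y|$. It therefore suffices to show that
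\begin{equation}\label{goal}
\limsup_N\frac1N\E\max_\sigma\Big\{\frac{|\bG\sigma|^2}{2N}+\sum_iX_i\sigma_i\Big\}\le\sup_{\rho>0}\Big\{\rho\,u(s,X/\rho)-\frac{\rho^2}2\Big\}.
\end{equation}
In Theorem B put $t^2=\beta\rho^2/\alpha$ and $\gamma=\beta\rho\zeta$. The function $\psi(r,\beta\rho x)/(\beta\rho)$ solves the equation in \eqref{PDE} with terminal value at most $|x|$, so it is at most $\Phi_\gamma$. Hence the left side of \eqref{goal} is at most $\beta^{-1}\log2+\sup_\rho T_\beta(\rho)$, where
\begin{multline*}
T_\beta(\rho)=\frac\alpha{2\beta}\Big(1+\log\frac{\beta\rho^2}\alpha\Big)-\frac{\rho^2}2\\
+\rho\inf_\zeta\Big\{\E\Phi_\gamma(0,X/\rho)+\frac\alpha2\int_0^1\Big(\frac1{\Gamma(r)}-\frac1{\beta\rho(1-r)}\Big)dr\Big\}.
\end{multline*}

Fix a bounded $\gamma_0$ and $L>0$. Such pairs suffice in the definition of $u$: truncate $\gamma$ and add the removed mass, plus a small constant, to $L$. When $\beta\rho>\max(L,\sup\gamma_0)$, take $\gamma=\gamma_0$ on $[0,1-L/(\beta\rho))$ and $\gamma=\beta\rho$ afterwards. Then $\Phi_\gamma\le\Phi_{\gamma_0}+L/2$. The integrand vanishes on the last interval, and before it $\Gamma(r)\ge L+\int_r^1\gamma_0-L\sup\gamma_0/(\beta\rho)$. So the expression in braces is at most $\cP(\gamma_0,L)+O(1/(\beta\rho))$ for the field $X/\rho$, with no error term if $\gamma_0=0$.

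Use the pair $(0,s)$ when $\beta\rho>s$, and $\zeta\equiv1$ otherwise. This shows that the last term of $T_\beta(\rho)$ is always at most $\E|X|+(1+s)\rho$. Hence near-maximizers $\rho_\beta$ of $T_\beta$ stay bounded as $\beta\to\infty$. Pass to a subsequence with $\rho_\beta\to\rho$. If $\rho>0$, the previous paragraph gives $\limsup T_\beta(\rho_\beta)\le\rho\,u(s,X/\rho)-\rho^2/2$. If $\rho=0$, the upper limit is at most $\E|X|$, which does not exceed the right side of \eqref{goal} by \eqref{sandwich}. \qed

\pf{Proposition \ref{p1}}
Put $t=|a|^2=1-\vt^2$. We first show that, if $0\le f''\le A$, then
\begin{equation}\label{Lind}
\E f(Y)\le\E f(\sqrt tZ)+0.1\,At .
\end{equation}
Let $j(z)=\E(\eta-z)_+-\E(Z-z)_+$, where $\eta$ is a sign. Then
\[
\E f(x+b\eta)-\E f(x+bZ)=b^2\int f''(x+bz)j(z)\,dz .
\]
The function $j$ is even and is negative for $z\ge1$. Also $j(0)=\frac12-\vp(0)$, $j'(0)=0$, and $j''=-\vp$ on $(0,1)$. So $j$ decreases on $[0,1]$, and $j(z)\le0.1011-0.19z^2$ on $[0,0.75]$. This gives $\int j_+<0.1$. Replacing the signs in $Y$ one at a time proves \eqref{Lind}.

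The first bound in \eqref{Y1} is \eqref{Lind} for $f(x)=\E|h+x+\vt Z|$, where $f''\le\sqrt{2/\pi}/\vt$. Next, $V=Y+\vt Z$ is symmetric, with $\E V^2=1$ and $\E V^4\le3$. Hence
\[
\E|h+V|=\E\max(h,|V|)=h+\E(|V|-h)_+ .
\]
The inequalities $(x-h)_+\le x^2/(4h)$ and $(x-h)_+\le27x^4/(256h^3)$ give \eqref{Y2}. For $h\le\frac12$ we have $\max(h,|V|)\le(1+V^2)/2$, so $\E|h+V|-u_0(h)\le1-\sqrt{2/\pi}<0.2022$. For $h\ge\frac12$ this difference is at most $h+1/(4h)-u_0(h)$. If $h\ge1.25$, this is at most $0.2$. On $[0.5,1.25]$ replace $u_0$ by its tangent at $1$. The resulting function is convex and is less than $0.18$ at both ends. This proves \eqref{Y1}.

We turn to \eqref{Y3}, and may assume $t>0$. Suppose first that $\vt\le0.68$. The pair $(0,s)$ bounds the left side by $s\vt+\E|h+Y+\vt Z|$. The right side is at least $s+u_0(h)-0.0352$. By \eqref{Y1} it suffices to check that
\[
0.3705(1-\vt)-\min\Big\{0.08\,\frac{1-\vt^2}\vt,\ 0.2022\Big\}\ge0.0352 .
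\]
For $\vt\le0.35$ use the second entry of the minimum. On $[0.35,0.68]$ use the first. This gives a concave function whose values at the two ends exceed $0.04$.

Now let $\vt\ge0.68$ and $X=(h+\sqrt tZ)/\vt$. Use a minimizer for $u(s,X)$ as a trial pair for the field $(h+Y)/\vt$. By \eqref{opt} and \eqref{Lind},
\begin{equation}\label{s1}
\vt\,u(s,(h+Y)/\vt)\le\vt\,u(s,X)+0.1\,t/\vt .
\end{equation}
Next let $(\gamma,L)$ be a minimizer for $u(s,h)$. Use $\tilde\gamma(r)=\vt\gamma(t+\vt^2r)$ and $\tilde L=L/\vt$ as a trial pair for $X$. By scaling, $\vt\Phi_{\tilde\gamma}(0,x/\vt)=\Phi_\gamma(t,x)$. By \eqref{PDE}, $\E\Phi_\gamma(t,h+W_t)\le\Phi_\gamma(0,h)$. Hence
\begin{equation}\label{s2}
\vt\,u(s,X)\le\Phi_\gamma(0,h)+\frac L2+\frac{s^2}2\int_t^1\frac{dr}\Lambda\le u(s,h)-\frac{s^2t}{2\Lambda(0)} .
\end{equation}
By \eqref{opt} and Lemma \ref{l2}(a), $s/\Lambda(0)\ge\sqrt{2/\pi}$. The loss in \eqref{s2} is thus at least $0.1478\,t$, while the gain in \eqref{s1} is at most $0.1471\,t$. \qed

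\pf{Proposition \ref{p2}}
The minimum of $u_0(x)-xm_0(\hat h)$ over $x$ is $2\vp(\hat h)$. Hence $R(h)\ge s-D+2\vp(\hat h)>0$. By \eqref{hess} and Lemma \ref{l2}(b), for almost every $h$,
\[
(hR)'=R-h^2u_{hh}\ge s-\Theta,\qquad \Theta=D+2\vp(h)\Big(\frac{h^2}{\sqrt{r_0}}-1\Big)_+ .
\]
We show that $\Theta<0.3705$.

For $h\le1$ we have $\sqrt{r_0}\ge m_0(h)\ge m_0(1)h$, so $h^2/\sqrt{r_0}\le1.465h$. The positive part vanishes for $h\le0.68$. Therefore $\Theta\le0.0352+0.465\cdot2\vp(0.68)<0.34$.

For $h\ge1$, Lemma \ref{l2}(c) gives $\Theta\le A(h)+B_1(h)$, where
\[
A=2\vp\,(h^2-1),\qquad B_1=2\vp h^2\big((1-c^2)^{-1/2}-1\big)+\vp\,\tau(c)/6 .
\]
The function $A$ is concave on $[1,2]$. It increases up to $\sqrt3$, where it attains its maximum $4\vp(\sqrt3)<0.35607$. The function $B_1$ is a combination of $h^2\vp^3$ and $\vp^3$ whose coefficients are power series in $c^2$ with nonnegative terms. Products of positive decreasing convex functions are decreasing and convex. So $B_1$ is decreasing on $[1,\infty)$ and convex on $[1.35,\infty)$. We have
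\[
B_1(1)<0.1003,\qquad B_1(1.35)<0.0444,\qquad B_1(1.68)<0.01414 .
\]
On $[1,1.35]$ we get $\Theta\le A(1.35)+B_1(1)<0.365$. On $[1.35,1.68]$ bound $A$ by its tangent at $1.65$, where $A=0.35230\ldots$ and $A'=0.09364\ldots$ The sum of this tangent and $B_1$ is convex, and it is less than $0.3693$ at both ends. For $h\ge1.68$ we get $\Theta<0.35607+0.01414<0.3703$. \qed

\pf{Proposition \ref{p3}}
We have
\[
S'=2\vp\,(h+1/h)-m_0/h^2,\qquad \tfrac12h^3S''=m_0-(h^5+2h)\vp .
\]
The last function has derivative $h^2(h^4-5h^2+2)\vp$, so on $[1,3]$ it first decreases and then increases. It is negative at $1$ and at $3$. Hence $S$ is concave on $[1,3]$.

Let $h\le1$ and $z=h^2$. By Lemma \ref{l2}(a), $u\ge s+hm_0+1.9118\,\vp$. The derivative of the right side in $z$ is $\frac12(m_0/h+0.0882\vp)$, which decreases. So the right side lies above its chord on $0\le z\le1$. For $s\ge s_-$ this gives $u\ge1.134+0.382z$, and therefore
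\[
\frac Kh\le\frac{1+z}{\sqrt{1+0.744z}}-(1.134+0.382z).
\]
This is negative. Indeed, the cubic $(1+0.744z)(1.134+0.382z)^2-(1+z)^2$ decreases on $[0,1]$ and exceeds $0.008$ at $z=1$.

For $h\ge1$, \eqref{Kdec} and Lemma \ref{l2}(c) give
\[
\frac Kh\le S(h)+B(h)-s,\qquad B=\frac{(1+h^2)\vp\,\tau(3c/2)}{2(1-c^2)}+\frac{\vp\,\tau(c)}6 .
\]
The functions $(1+h^2)\vp^3$, $\vp^3$ and $c^2$ are decreasing and convex on $[1,\infty)$. As in the previous proof, so is $B$. Its values satisfy
\[
B(1)<0.15355,\quad B(1.6)<0.016002,\quad B(2.05)<0.001815,\quad B(2.14)<0.001097 .
\]
On each interval in the table we bound $S$ by its tangent at $h_*$. The sum of the tangent and $B$ is convex, so it suffices to evaluate it at the two ends. The last two columns are upper bounds for these values.
\[
\begin{array}{c|c|c|r|c|c}
\text{interval}&h_*&S(h_*)&S'(h_*)\ \ &\text{left end}&\text{right end}\\\hline
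[1,\,1.6]&1.3&0.277570&0.232043&0.36160&0.36320\\{}
[1.6,\,2.05]&2&0.369268&0.031330&0.37274&0.37266\\{}
[2.05,\,2.14]&2.1&0.371210&0.007965&0.37263&0.37263\\{}
[2.14,\,3]&2.14&0.371356&-0.000586&0.37246&0.37090
\end{array}
\]
For $h\ge3$ we have $S+B<\frac13+0.0011$. All these bounds are less than $s_+$. Those for $[1,1.6]$ and $[3,\infty)$ are less than $s_-$. \qed

\pf{Proposition \ref{p4}}
Let $h=2.14$. Then $\vp(h)=0.0404075\ldots$, $c^2=0.0083156\ldots$ and $S(h)=0.3713555\ldots$ For $s<0.3705$ the assertion follows from \eqref{Kdec}, since $D,d\ge0$. So let $0.3705\le s\le s_-$, and note that $s-S(h)<1.29\cdot10^{-4}$.

We bound $D$ from below by \eqref{DC}, with the trial pair
\[
\gamma=20\cdot1_{[r_1,1)},\qquad r_1=1-\theta,\qquad\theta=0.0025,\qquad L=s-0.05 .
\]
Here $\Lambda(0)=s$, and
\[
C\le\frac{20\,\theta^2}4+\frac{400\,\theta^3}{6(s-0.05)}<3.46\cdot10^{-5}.
\]
Define $f$ and $\bar f$ by \eqref{f}, with $r_1$ in place of $r_0$. We have $\Phi_\gamma(r_1,x)=\frac1{20}\log\E e^{20|x+W_\theta|}$ and $20\sqrt\theta=1$. Computing the Gaussian integral gives
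\[
f(x)=\bar f(x)-\sqrt\theta\,\log\big(1+\chi(|x|/\sqrt\theta)\big),\qquad\chi(z)=e^{-2z}H(z-1)-H(z+1).
\]
The function $\chi$ decreases from $\chi_0=m_0(1)$ to $0$, with $|\chi'(z)|=2e^{-2z}H(z-1)\le1+\chi_0$. Integration by parts gives $\int_0^\infty\chi=\frac12-\vp(1)$. Hence
\[
\int_0^\infty\log(1+\chi)\le\frac12-\vp(1)-\frac1{1+\chi_0}\int_0^{\chi_0}\big(x-\log(1+x)\big)dx<0.2581-0.0238<0.235 .
\]
Since $\int\bar f=\theta$ and $\int x^2\bar f=\theta^2/2$, we get $\int f\ge0.53\,\theta$ and $\int x^2f\le\theta^2/2$. As $f$ is even and nonnegative, and $\vp_{r_1}(h)>0.04017$,
\[
\Delta(h)=\vp_{r_1}(h)\int f(x)e^{-x^2/2r_1}\cosh\frac{hx}{r_1}\,dx\ge0.04017\Big(0.53\,\theta-\frac{\theta^2}{4r_1}\Big)>5.31\cdot10^{-5}.
\]
Thus $D>1.85\cdot10^{-5}$.

In Lemma \ref{l2}(c) we have $\vp\,\tau(c/2)/6<0.71\cdot10^{-5}$ and $\vp\,c^4/(2(1-c^2))<0.15\cdot10^{-5}$. So $d/h>2.84\cdot10^{-5}$. By \eqref{Kdec},
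\[
\frac{K(s,h)}h>-1.29\cdot10^{-4}+1.85\cdot10^{-5}+5.5796\cdot2.84\cdot10^{-5}>4\cdot10^{-5}>0 . \qquad\qed
\]

\end{document}
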